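\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\O{{\mathcal O}}\def\cA{{\mathcal A}}\def\cF{{\mathcal F}}\def\cP{{\mathcal P}}
\def\Cl{{\rm Cl}}\def\Aut{{\rm Aut}}\def\Res{{\rm Res}}\def\adj{{\rm adj}}\def\Ht{{\rm ht}}\def\disc{{\rm disc}}
\def\ep{\epsilon}\def\fp{{\mathfrak p}}\def\ba{{\bf a}}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Malle's conjecture for $S_4\times S_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the number of fields of degree $16$, with Galois group $S_4\times S_4$ and absolute discriminant at most $X$, is $C_1X^{1/4}\log X+C_0X^{1/4}$ up to a power saving error, where $C_1$ is an explicit product of local masses. This establishes the strong form of Malle's conjecture for this group over $\Q$. The difficulty lies in bounding the pairs of quartic fields that share much of their ramification. We do so by combining a gap principle for the $2$-torsion in class groups of cubic fields with an estimate for $3$-torsion over the quadratic discriminants divisible by a given integer.
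\end{abstract}

\part{Introduction}

\section{Statements of the results}

Given a transitive group $G\subset S_n$, how many number fields of degree $n$ have Galois group $G$ and absolute discriminant at most $X$? Write $N(G,X)$ for the number of such fields up to isomorphism. Malle \cite{Malle1,Malle2} conjectured that
\[
N(G,X)\sim cX^{1/a}(\log X)^{b-1}
\]
for some $c>0$. Here $a$ is the least {\it index} ($n$ minus the number of cycles) of a nontrivial element of $G$, and $b$ is the number of rational conjugacy classes having that index. The conjecture is known for abelian groups \cite{Wright}, for $S_3$ by Davenport--Heilbronn \cite{DH}, for $D_4$ by Cohen--Diaz y Diaz--Olivier \cite{CDO}, and for $S_4$ and $S_5$ by Bhargava \cite{dodqf,dodpf}. Kl\"uners \cite{KlCounter} showed that the value of $b$ is wrong for certain groups.

The conjecture for two groups does not formally imply it for their product. Wang \cite{Wang} gave a framework for counting composita, in which the additional input is a uniformity estimate for the primes ramified in both factors. This led to proofs for $S_n\times A$, with $n\in\{3,4,5\}$ and $A$ abelian, by Wang and by Masri--Thorne--Tsai--Wang \cite{MTTW}, and for certain nilpotent $A$ by Mishra--Ray \cite{MR}. In these works the second factor is controlled by class field theory. Alberts--Lemke Oliver--Wang--Wood \cite{ALOWW} treat many further groups whose elements of least index lie in a proper normal subgroup.

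Here we consider $S_4\times S_4$ in its product action on $16$ points. The elements of least index are the transpositions of the two factors. They generate the group, and give $a=4$ and $b=2$. For an \'etale algebra $A$ over $\Q_p$, let $\Delta(A)$ be the power of $p$ generating its discriminant ideal, and put
\begin{equation}\label{eq:mass}
m_p:=\sum_{A_1,A_2}\frac{\Delta(A_1\otimes A_2)^{-1/4}}{\#\Aut(A_1)\,\#\Aut(A_2)},
\end{equation}
where $A_1$ and $A_2$ run over the quartic \'etale algebras over $\Q_p$. Our main result is the following.

\begin{Theorem}\label{thm:main}
There are constants $C_0$ and $\delta>0$ such that
\[
N(S_4\times S_4,X)=C_1X^{1/4}\log X+C_0X^{1/4}+O(X^{1/4-\delta}),
\qquad
C_1=\frac{25}{4608}\prod_p\Bigl(1-\frac1p\Bigr)^2m_p.
\]
For $p\geq5$, we have $m_p=1+2p^{-1}+p^{-3/2}+7p^{-2}+3p^{-5/2}+9p^{-3}+2p^{-7/2}$.
\end{Theorem}

The term $p^{-3/2}$ is the source of the difficulty. If $K_1$ and $K_2$ both have a transposition as inertia at $p$, then only $p^6$ divides the discriminant of $K_1K_2$, rather than $p^8$. So pairs with a large common factor in their discriminants are counted early. To control them we need a bound in which the common factor may be as large as the discriminants themselves. For squarefree $a$ prime to $6$, let $N_4(a,X)$ be the number of $S_4$-quartic fields of absolute discriminant at most $X$ whose inertia group at each $p\mid a$ is generated by a transposition.

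\begin{Theorem}\label{thm:meansquare}
For $A,n\geq1$ we have
\[
\sum_{a\leq A}N_4(a,an)^2\ll_\ep (An)^\ep A^{22/15}n^2.
\]
\end{Theorem}

The expected size of this sum is $An^2$. What Theorem \ref{thm:main} requires is an exponent of $A$ below $3/2$. We deduce Theorem \ref{thm:meansquare} from two estimates for class groups. Write $h_2(F)=\#\Cl(F)[2]$ for a cubic field $F$, and $h_3(d)=\#\Cl(\Q(\sqrt d))[3]$.

\begin{Theorem}\label{thm:h2}
As $F$ ranges over cubic fields, we have
\[
\sum_{|\Delta(F)|\leq X}h_2(F)^2\ll_\ep X^{1+\ep}.
\]
\end{Theorem}

\begin{Theorem}\label{thm:h3}
Let $a$ be squarefree and prime to $6$. As $d$ ranges over discriminants of quadratic fields, we have
\[
\sum_{|d|\leq X,\ a\mid d}h_3(d)\ll_\ep \frac{X^{1+\ep}}{a^{8/15}}.
\]
\end{Theorem}

\begin{Remark}
\begin{itemize}
\item[(a)] Kl\"uners \cite{KlS4} proved that there are $O(|D|^{1/2+\ep})$ quartic $S_4$-fields of discriminant $D$. For bounded $n$, this gives Theorem \ref{thm:meansquare} with the exponent $3/2$, which just fails to be enough. Counts of quartic fields with local conditions, as in \cite{BBP,EPW}, apply when $n$ exceeds a large power of $A$. Neither reaches the range in between.
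\item[(b)] Bhargava's mean value of $h_2(F)$ \cite{dodqf}, together with the pointwise bound of \cite{BSTTTZ}, gives Theorem \ref{thm:h2} with exponent $1.2784\ldots$ in place of $1$, which is too weak for us. For monogenized cubic fields ordered by height, the second moment was bounded by Bhargava--Shankar--Swaminathan \cite{BSS}.
\item[(c)] The proof gives $\delta=10^{-7}$, a value we have not tried to improve. We obtain $C_0$ only as a limit.
\end{itemize}
\end{Remark}

\section{Outline of the proofs}

\subsection{Proof strategy: Theorems \ref{thm:main} and \ref{thm:meansquare}}

As in \cite{Wang}, we sort pairs $(K_1,K_2)$ by the product $e$ of the primes ramified in both. There are three steps.
\begin{enumerate}
\item For small $e$, we count the pairs using Bhargava's theorem with a power saving error term, and the hyperbola method.
\item For large $e$, Cauchy--Schwarz separates $K_1$ from $K_2$, and leaves sums like the one in Theorem \ref{thm:meansquare}.
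\item The first step produces a secondary coefficient for each $e$, about which we know little. To sum these coefficients, we test the expansion against the bound from the second step at a well chosen height. This way of bounding unknown coefficients is taken from Shankar--Tsimerman \cite[\S12.3]{ST}.
\end{enumerate}
A quartic field is described, up to few choices, by a cubic field $F$, a conductor, and an element of $\Cl(F)[2]$. A second application of Cauchy--Schwarz therefore reduces Theorem \ref{thm:meansquare} to Theorems \ref{thm:h2} and \ref{thm:h3}. What matters in the latter is that $8/15>1/2$.

\subsection{Proof strategy: Class groups}

Let $f$ be a binary cubic form corresponding to $F$. A $2$-torsion class gives a lattice of rank $3$, and a vector in this lattice gives a binary quadratic form $q$. Two classes thus give a pair $(q,q')$, and the supply of such pairs is just small enough for Theorem \ref{thm:h2}. So we must show that one pair comes from few forms $f$.

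If $f_1$ and $f_2$ give the same pair, with the same auxiliary data, then we find an identity $f_1f_2-\gamma^2=qq'h$. The quadratic form $h$ comes from a vector in the lattice of the {\it product} of the two classes. We order the three classes, and choose the size of $q'$, so that this vector is too short to be nonzero. Then $f_1=f_2$.

For Theorem \ref{thm:h3}, we use work of Ellenberg--Venkatesh \cite{EV} and Heath-Brown--Pierce \cite{HBP} when $X/a$ is small. When $X/a$ is large, we count cubic forms with a given double root modulo $a$, using resultants to keep them apart.

\subsection*{Outline of the paper}

Part II collects the results we quote. In Part III we prove Theorem \ref{thm:h2} (\S4) and Theorem \ref{thm:h3} (\S5). Part IV uses only the statements of these two theorems. We prove Theorem \ref{thm:meansquare} and a tail estimate in \S6, and Theorem \ref{thm:main} in \S7. Implied constants may depend on $\ep>0$, whose value may change between occurrences.

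\part{Setup}

\section{Preliminaries}

\subsection{Composita and their discriminants}

Let $K_1$ and $K_2$ be $S_4$-quartic fields. Every nontrivial quotient of $S_4$ maps onto $C_2$. Hence the Galois closures of $K_1$ and $K_2$ are linearly disjoint exactly when their quadratic resolvent fields differ. In that case $K_1\otimes K_2$ is an $S_4\times S_4$-field, and all such fields arise in this way. The only subgroups of index $4$ containing $S_3\times S_3$ are $S_3\times S_4$ and $S_4\times S_3$, so the field determines $\{K_1,K_2\}$. Put
\[
\Ht(K_1,K_2):=|\Delta(K_1\otimes K_2)|^{1/4}.
\]
Then $2N(S_4\times S_4,X)$ is the number of ordered pairs with distinct quadratic resolvents and height at most $X^{1/4}$.

The {\it type} of a quartic field at a prime $p\geq5$ is the cycle type of a generator of inertia, written $1$, $2$, $22$, $3$ or $4$. Cycles of lengths $i$ and $j$ give $\gcd(i,j)$ cycles in the product action. So if the two fields have types $\sigma$ and $\tau$ at $p$, the exponent $w(\sigma,\tau)$ of $p$ in their height is as follows.
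\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
w&1&2&22&3&4\\\hline
1&0&1&2&2&3\\
2&1&3/2&2&5/2&3\\
22&2&2&2&3&3\\
3&2&5/2&3&5/2&7/2\\
4&3&3&3&7/2&3
\end{array}
\end{equation}
The sum of $1/\#\Aut(A)$ over the quartic \'etale $\Q_p$-algebras of type $\sigma$ equals
\[
\tfrac1{24}\#\{(g,\phi)\in S_4^2:\ g\text{ has type }\sigma,\ \phi g\phi^{-1}=g^p\}=1.
\]
Thus $m_p=\sum_{\sigma,\tau}p^{-w(\sigma,\tau)}$, which is the value given in Theorem \ref{thm:main}.

\subsection{Resolvent fields}

Write the discriminant of a noncyclic cubic field as $\Delta(F)=d(F)c(F)^2$, with $d(F)$ fundamental and $c(F)\geq1$. If $F$ is the cubic resolvent of the $S_4$-quartic field $K$, then $\Delta(K)=\Delta(F)m^2$ for an integer $m\geq1$. A prime $p\geq5$ divides $d(F)$ when $K$ has type $2$ or $4$, divides $c(F)$ when $K$ has type $3$, and divides $m$ when $K$ has type $22$ or $4$. We use two standard consequences of class field theory; see \cite[\S8]{BST} for the first, and \cite{Baily} or the proof of \cite[Proposition 23]{dodqf} for the second.

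\begin{lemma}\label{lem:cft}
There are $O(c^\ep h_3(d))$ cubic fields with $d(F)=d$ and $c(F)=c$. There are $O(m^\ep h_2(F))$ quartic $S_4$-fields with cubic resolvent $F$ and discriminant $\Delta(F)m^2$.
\end{lemma}

\subsection{Quartic fields with local conditions}

Let $M$ be a squarefree multiple of $6$. For $p\mid M$, let $\Sigma_p$ be a set of quartic \'etale $\Q_p$-algebras. For other $p$, let $\Sigma_p$ be the set of all of them.

\begin{proposition}\label{prop:local}
For $y\geq1$, the number of $S_4$-quartic fields $K$ with $|\Delta(K)|\leq y$ and $K\otimes\Q_p\in\Sigma_p$ for all $p$ is
\[
c_\Sigma\,y+O(M^{24}y^{1-1/400}),\qquad
c_\Sigma=\frac5{24}\prod_p\Bigl(1-\frac1p\Bigr)\sum_{A\in\Sigma_p}\frac1{\Delta(A)\,\#\Aut(A)}.
\]
\end{proposition}

\begin{proof}
The main term is Bhargava's \cite{dodqf,mass}. For the error term, recall from \cite{HCL3} that quartic rings with a cubic resolvent correspond to classes of pairs of integral ternary quadratic forms. Consider the classes giving orders in $S_4$-fields, of absolute discriminant at most $y$. We need two estimates of Belabas--Bhargava--Pomerance \cite[\S4]{BBP}, which are used in the same way in \cite[\S4]{EPW}. First, an invariant set of density $\nu$, defined by congruences modulo $m$, contains $\kappa\nu y+O(m^{12}y^{11/12+\ep})$ of these classes, where $\kappa$ is an absolute constant. Second, for squarefree $k$, only $O(y^{1+\ep}/k^2)$ of them are nonmaximal at every prime dividing $k$.

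Maximality at the primes dividing $M$, together with the conditions $\Sigma_p$, is defined modulo a bounded multiple of $M^2$. Nonmaximality at the primes dividing $k$ is defined modulo $k^2$, and has density $O(k^{-2+\ep})$. Apply inclusion-exclusion over $k$ prime to $M$, with the first estimate for $k\leq T$ and the second for $k>T$. The error is $O(M^{24}T^{25}y^{11/12+\ep}+y^{1+\ep}/T)$, and we take $T=y^{1/312}$.
\end{proof}

\subsection{Binary forms}\label{sec:forms}

Given $t\geq1$ and a binary form $\phi$, put $\phi^t(x,y)=\phi(tx,y/t)$, and let $|\phi|$ be the largest absolute value of a coefficient of $\phi^t$. This substitution preserves discriminants and resultants. For forms of bounded degree we have $|\phi\psi|\asymp|\phi||\psi|$. No implied constant will depend on $t$.

Under the Delone--Faddeev correspondence, the ring of integers of a cubic field $F$ gives a ${\rm GL}_2(\Z)$-class of primitive irreducible integral binary cubic forms of discriminant $\Delta(F)$. We call these the {\it forms of $F$}.

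\begin{lemma}\label{lem:reduction}
There is a compact set $\Omega$ of real binary cubic forms of nonzero discriminant with the following property. If $H^4\leq|\Delta(F)|<16H^4$, then for some power of two $t$, with $1\leq t\ll H^{1/3}$, at least $t^2$ forms $f$ of $F$ satisfy $H^{-1}f^t\in\Omega$.
\end{lemma}

\begin{proof}
Real forms of nonzero discriminant make up two ${\rm GL}_2(\R)$-orbits. So Gauss's fundamental domain provides one such $f$ and $t$, for a suitable $\Omega$; see \cite[\S5]{BST}. The $x^3$-coefficient of $f$ is a nonzero integer, whence $t^3\ll H$. After enlarging $\Omega$, the forms $f(x+jy,y)$ with $0\leq j<t^2$ also qualify.
\end{proof}

Let $\cF(H,t)$ be the set of all forms $f$ of cubic fields with $H^{-1}f^t\in\Omega$. For $t\ll H^{1/3}$, it has $O(H^4)$ elements.

\part{Bounding the Class Groups}

\section{The mean square of the $2$-torsion}

In this section we prove Theorem \ref{thm:h2}. Fix $0<\eta<1$, let $H$ be large in terms of $\eta$, let $1\leq t\ll H^{1/3}$, and put $T=H^\eta$.

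\subsection{Lattices and symmetric matrices}

Let $f\in\cF(H,t)$ have leading coefficient $a_f$. Let $F=\Q(\theta)$ with $f(\theta,1)=0$, and let $J=\O_F+\O_F\theta$. By Gauss's lemma, $N(J)=1/|a_f|$. The lattice $\Z+\Z\theta+\Z\theta^2$ lies in $J^2$, and both have discriminant $\Delta(F)/a_f^4$. Hence $q\mapsto q(\theta,1)$ identifies the integral binary quadratic forms with $J^2$.

Define the group
\[
S_f:=\{\alpha\in F^\times:\ N(\alpha)>0,\ (\alpha)=I^2\text{ for a fractional ideal }I\}/F^{\times2}.
\]
It maps onto $\Cl(F)[2]$, since $N(-1)=-1$. Its elements have square norm, so a class represented by a rational number is trivial.

For $\alpha$ and $I$ as above, put
\[
L_\alpha:=I^{-1}J=\{v\in F:\alpha v^2\in J^2\}.
\]
For $v,w\in L_\alpha$, let $G_\alpha(v,w)$ be the integral binary quadratic form whose value at $(\theta,1)$ is $-\alpha vw$. For each embedding $\sigma$ of $F$ in ${\mathbb C}$, let $r_\sigma$ be the length of the vector $(\sigma\theta/t,t)$, which is a zero of $f^t$. We give $L_\alpha\otimes\R$ the Euclidean norm
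\[
\|v\|^2:=\sum_\sigma r_\sigma^{-2}|\sigma(\alpha v^2)|,
\]
and let $\lambda(\alpha)$ be the least value of $\|v\|^2$ on $L_\alpha\setminus\{0\}$. Up to isomorphism, all of this depends only on the class of $\alpha$ in $S_f$.

The matrix $\cA$ in the next lemma is the pair of ternary quadratic forms that Bhargava \cite{HCL2} attaches to an ideal class of order two. We give the construction because we need bounds for its entries.

\begin{lemma}\label{lem:pencil}
Write $L=L_\alpha$ and $G=G_\alpha$.
\begin{itemize}
\item[{\rm (a)}] We have $|G(v,w)|\ll\|v\|\|w\|$ and $|G(v,v)|\asymp\|v\|^2$. The covolume of $L$ is $\asymp H$.
\item[{\rm (b)}] The symmetric pairing $\cA:=fG^{-1}$ on the dual lattice $L^\vee$ takes values in integral linear forms. In dual bases, $\det\cA=f$ and $\adj\,\cA=G$. Moreover, $|\cA(\xi,\xi')|\ll H\|\xi\|\|\xi'\|$ on $L^\vee\otimes\R$.
\item[{\rm (c)}] If $\alpha\neq1$ in $S_f$ and $0\neq v\in L$, then $G(v,v)$ has nonzero discriminant.
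\end{itemize}
\end{lemma}

\begin{proof}
Lagrange interpolation gives
\begin{equation}\label{eq:lagrange}
G(v,w)=-\sum_\sigma r_\sigma^{-2}\sigma(\alpha vw)E_\sigma,\qquad
E_\sigma:=r_\sigma^2\prod_{\tau\neq\sigma}\frac{x-(\tau\theta)y}{\sigma\theta-\tau\theta}.
\end{equation}
Since $H^{-1}f^t\in\Omega$, the zeros of $f^t$ in $\P^1({\mathbb C})$ are uniformly separated. So the $E_\sigma^t$ form a basis of the complex quadratic forms, lying in a fixed compact set of bases. This proves the first two claims. Taking determinants in \eqref{eq:lagrange}, in a basis of $L$, we find
\[
\det G=\frac{N(\alpha)\,\disc(L)}{a_f^2\,\disc(J^2)}f^2=f^2.
\]
Also, $|\det G|$ is the square of the covolume of $L$ times $|\prod_\sigma E_\sigma|\asymp1$. This proves (a).

The matrix $G$ has rank one at $(\theta,1)$, so $f$ divides each of its $2\times2$ minors. As $f$ is primitive, $\cA=\adj(G)/f$ is integral, and the two identities follow from $\det G=f^2$. In an orthonormal basis, $G$ has entries of size $O(1)$, and $\cA$ equals $\adj(G)/f$ times the square of the covolume. This proves (b).

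If $G(v,v)$ has discriminant zero, it is a rational multiple of the square of a linear form. The class of $\alpha$ is then represented by a rational number, and is trivial.
\end{proof}

\subsection{The block attached to a vector}

Let $\alpha\neq1$, and let $v\in L_\alpha$ be primitive with $\|v\|^2\asymp Q$. Choose a basis $\xi_1,\xi_2,\xi_3$ of $L_\alpha^\vee$ with $\xi_1(v)=\xi_2(v)=0$ and $\xi_3(v)=1$. In this basis, write
\[
\cA=\begin{pmatrix}P&u\\u^{\sf T}&\ell\end{pmatrix},
\]
where $P$ is a symmetric $2\times2$ matrix of integral linear forms. We call $P$ a {\it block} of $v$, and $u$ its {\it border}. Writing $P^\#=\adj\,P$, we have
\begin{equation}\label{eq:block}
q:=G_\alpha(v,v)=\det P,\qquad f=q\ell-u^{\sf T}P^\#u.
\end{equation}
Lemma \ref{lem:pencil}(c) gives $1\leq|\disc(q)|\ll Q^2$, so $Q\gg1$.

Let $\cP(Q,b)$ be the set of symmetric matrices of integral linear forms with
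\[
|P_{11}|\ll b,\qquad |P_{12}|\ll Q^{1/2},\qquad |P_{22}|\ll Q/b,
\]
for suitable absolute implied constants.

\begin{lemma}\label{lem:block}
There is a power of two $b$, with $t^{-1}\ll b\ll Q^{1/2}$, such that the following hold.
\begin{itemize}
\item[{\rm (a)}] The vector $v$ has $\gg Q^{1/2}/b$ distinct blocks $P\in\cP(Q,b)$, each with a border of the form $u=\bar u+Pz$, where $z\in\R^2$ and the two entries of $\bar u$ have sizes $O((Hb/Q)^{1/2})$ and $O((H/b)^{1/2})$.
\item[{\rm (b)}] We have $\#\cP(Q,b)\ll(Q^{1/2}/b)\cdot Q^3(1+t^2/Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
The lattice $v^\perp\subset L_\alpha^\vee$ has covolume $\asymp Q^{1/2}/H$. Take a reduced basis $\xi_1,\xi_2$ of it, and $b\asymp H\|\xi_1\|^2$. Then $b\ll Q^{1/2}$ and $H\|\xi_2\|^2\asymp Q/b$. The last estimate persists when $\xi_2$ is replaced by $\xi_2+j\xi_1$ with $0\leq j\leq Q^{1/2}/b$. By Lemma \ref{lem:pencil}(b), the resulting blocks lie in $\cP(Q,b)$. We have $P_{11}\neq0$, since $\disc(q)\neq0$. So these blocks are distinct, and $b\gg t^{-1}$.

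Write $\xi_3=\bar\xi+z_1\xi_1+z_2\xi_2$ with $\bar\xi$ orthogonal to $\xi_1$ and $\xi_2$. Then $\|\bar\xi\|=1/\|v\|$. The entries $\cA(\xi_i,\bar\xi)$ of $\bar u$ have the stated sizes, again by Lemma \ref{lem:pencil}(b).

For $\beta\gg t^{-1}$, the number of integral linear forms of size $O(\beta)$ is $\ll(1+\beta/t)(1+\beta t)\ll\beta^2(1+t/\beta)$. The entries of a block are not all multiples of $y$, since $\disc(q)\neq0$. Hence $Q/b\gg t$, and
\[
\#\cP(Q,b)\ll Q^3\Bigl(1+\frac tb\Bigr)\Bigl(1+\frac t{Q^{1/2}}\Bigr)
\ll\frac{Q^{1/2}}b\,Q^3\Bigl(1+\frac t{Q^{1/2}}\Bigr)^2.\qedhere
\]
\end{proof}

\subsection{Choosing the two vectors}

Call $(f,\alpha,\alpha')$ {\it admissible} if $f\in\cF(H,t)$, the classes $\alpha,\alpha',\alpha\alpha'\in S_f$ are nontrivial, and
\[
\lambda(\alpha)\leq\lambda(\alpha'),\qquad\lambda(\alpha)\leq\lambda(\alpha\alpha').
\]
Its {\it level} is the power of two $Q$ with $Q\leq\lambda(\alpha)<2Q$. Then $1\ll Q\ll H^{2/3}$, the upper bound coming from Minkowski's theorem. Put
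\begin{equation}\label{eq:Q'}
Q':=TH^2/Q^2,
\end{equation}
so that $Q'\gg H^{2/3}\gg t^2$. For each admissible triple, fix a shortest nonzero vector $v\in L_\alpha$ and put $q=G_\alpha(v,v)$. We have no control over this vector. The second vector will be long enough to be put in general position with respect to it.

\begin{lemma}\label{lem:second}
There are $\gg Q'^{3/2}H^{-1-\ep}$ primitive vectors $v'\in L_{\alpha'}$ with $\|v'\|^2\asymp Q'$ such that $q'=G_{\alpha'}(v',v')$ has the following properties.
\begin{itemize}
\item[{\rm (i)}] $|\Res(q,q')|\gg Q^2Q'^2$.
\item[{\rm (ii)}] The forms $f$, $q$ and $q'$ have no common zero in $\P^1(\overline\F_p)$, for any $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w_1,w_2,w_3$ be a reduced basis of $L'=L_{\alpha'}$. We have $\prod\|w_i\|\asymp H$ and $\|w_i\|^2\geq Q$. Hence $\|w_i\|^2\ll H^2/Q^2=Q'/T$ for each $i$.

Let $z_1,z_2\in{\mathbb C}^2$ be unit vectors representing the zeros of $q^t$. Then
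\[
|\Res(q,q')|\asymp Q^2\,|(q')^t(z_1)\,(q')^t(z_2)|.
\]
By \eqref{eq:lagrange}, each $w\mapsto G_{\alpha'}(w,w)^t(z_i)$ is a complex valued quadratic form of norm $\asymp1$ on $L'\otimes\R$. Their product is therefore $\gg1$ in absolute value on some ball of radius $\asymp1$, on which $\|w\|\asymp1$. Dilating by $Q'^{1/2}$, we obtain intervals $I_i$ of lengths
\[
|I_i|\asymp Q'^{1/2}/\|w_i\|\gg T^{1/2},
\]
such that $v'=\sum n_iw_i$ satisfies $\|v'\|^2\asymp Q'$ and (i) whenever $n_i\in I_i$.

The zeros of $f$ modulo $p$ are the reductions of $(\theta:1)$ at the primes $\fp\mid p$ of $F$. The form $q$ vanishes at such a point exactly when $\fp$ divides $q(\theta,1)J^{-2}=(vL_\alpha^{-1})^2$, an ideal of norm $H^{O(1)}$. So (ii) holds if $v'\notin\fp L'$ for every $\fp$ dividing this ideal.

Fix a class of $v'$ modulo $30L'$ lying outside $\fp L'$ for all $\fp\mid30$. For each remaining $\fp$, choose a nonzero $\F_p$-linear form in $n_1,n_2,n_3$ vanishing on $\fp L'$, and require it to be nonzero at $v'$. Now choose $n_1\neq0$, $n_2$ and $n_3$ in turn, imposing each condition on the last variable that occurs in it. To make $v'$ primitive, also require $p\nmid n_2$ for all $p\geq7$ dividing $n_1$. At each stage we exclude at most four classes modulo each of $O(\log H/\log\log H)$ primes $p\geq7$. Since $|I_i|\gg H^{\eta/2}$, inclusion-exclusion leaves $\gg|I_i|H^{-\ep}$ values of $n_i$. Finally, $\prod|I_i|\asymp Q'^{3/2}/H$.
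\end{proof}

\subsection{The gap principle}

Fix $Q$, $b$ and $b'$. Say that $f$ {\it lies over} $(P,P')\in\cP(Q,b)\times\cP(Q',b')$ if there is an admissible triple $(f,\alpha,\alpha')$ of level $Q$, and a vector $v'$ as in Lemma \ref{lem:second}, such that $P$ and $P'$ are blocks of $v$ and $v'$ as in Lemma \ref{lem:block}(a).

\begin{proposition}\label{prop:gap}
At most $O(H^\ep)$ forms $f$ lie over any pair $(P,P')$.
\end{proposition}

\begin{proof}
Let $f_0,f_1,\ldots$ be these forms, with borders $u_i$ and $u_i'$. Put $q=\det P$ and $q'=\det P'$, and define integral cubic forms
\[
\gamma_{ij}:=-u_i^{\sf T}P^\#u_j,\qquad\gamma'_{ij}:=-u_i'^{\,\sf T}P'^{\#}u_j'.
\]
Every $2\times2$ minor of $(\gamma_{ij})$ is divisible by $\det P^\#=q$. Together with \eqref{eq:block}, this gives
\begin{equation}\label{eq:rankone}
\gamma_{ij}^2\equiv f_if_j,\qquad f_0\gamma_{ij}\equiv\gamma_{0i}\gamma_{0j}\pmod q.
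\end{equation}
The same holds for the $\gamma'_{ij}$ modulo $q'$.

\medskip\noindent{\bf Step 1: Sorting the forms.}
Let $W\subset\P^1_\Z$ be the closed subscheme $q=q'=0$. It has no points in characteristic zero, by (i). By (ii), no $f_i$ vanishes at a point of $W$; in particular, $W$ contains no fibre of $\P^1_\Z$. So $W$ is the spectrum of a finite ring $R$. Its fibres have length at most $2$, and lie over primes dividing $\Res(q,q')$. By \eqref{eq:rankone}, the ratio
\[
\zeta_i:=\gamma_{0i}/\gamma'_{0i}\in R^\times
\]
is well defined and satisfies $\zeta_i^2=1$.

A local factor of $R$ of odd order has two square roots of unity. A local factor $B$ of even order is generated additively by two elements, so $\#(B/4B)\leq16$ and $\#B[2]\leq4$. If $\zeta^2=1$ and $\zeta\equiv1\pmod{4B}$, then $\zeta+1$ is twice a unit, so $\zeta-1\in B[2]$. Thus $B$ has at most $64$ square roots of unity. It follows that $\zeta_i$ takes $O(H^\ep)$ values. It remains to show that $\zeta_i=\zeta_j$ implies $f_i=f_j$.

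\medskip\noindent{\bf Step 2: A square root modulo $qq'$.}
Suppose $\zeta_i=\zeta_j$. Then \eqref{eq:rankone} shows that $\gamma_{ij}=\gamma'_{ij}$ on $W$. Since $W$ has codimension two, the Koszul complex
\[
0\to\O(-1)\to\O(1)^2\to\O(3)\to\O_W(3)\to0
\]
is exact on $\P^1_\Z$. As $H^1(\P^1_\Z,\O(-1))=0$, there are integral linear forms $\ell,\ell'$ with $\gamma_{ij}-\gamma'_{ij}=q\ell+q'\ell'$. Put $\gamma=\gamma_{ij}-q\ell$. Then $f_if_j-\gamma^2$ is divisible by both $q$ and $q'$, which are coprime in $\Z[x,y]$. Hence
\begin{equation}\label{eq:h}
f_if_j-\gamma^2=qq'h
\end{equation}
for an integral quadratic form $h$.

\medskip\noindent{\bf Step 3: The size of $h$.}
Since $P^\#P=q$, the form $\gamma_{ij}$ is congruent modulo $q$, over $\R$, to $\bar\gamma=-\bar u_i^{\sf T}P^\#\bar u_j$. Lemma \ref{lem:block}(a) gives $|\bar\gamma|\ll H$. Likewise $\gamma'_{ij}$ is congruent modulo $q'$ to a real form $\bar\gamma'$ of size $O(H)$. Thus
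\[
\gamma=\bar\gamma+(q/Q)k=\bar\gamma'+(q'/Q')k'
\]
for real linear forms $k$ and $k'$. The linear map $(k,k')\mapsto(q/Q)k-(q'/Q')k'$ is bounded in our norms, and its determinant is $\gg1$ in absolute value by (i). So $|k|\ll H$, and $|\gamma|\ll H$. Now \eqref{eq:Q'} and \eqref{eq:h} give
\[
|h|\ll H^2/(QQ')=Q/T.
\]

\medskip\noindent{\bf Step 4: The third class.}
Let $\theta,\alpha,\alpha',v,v'$ be the data belonging to $f_i$. Evaluate \eqref{eq:h} at $(\theta,1)$, where $q$ and $q'$ take the values $-\alpha v^2$ and $-\alpha'v'^2$. We obtain
\[
h(\theta,1)=-\alpha\alpha'w^2,\qquad w:=\frac{\gamma(\theta,1)}{\alpha\alpha'vv'}.
\]
Since $h(\theta,1)\in J^2$, we have $w\in L_{\alpha\alpha'}$ and $h=G_{\alpha\alpha'}(w,w)$. Therefore $\|w\|^2\ll Q/T$. But $\lambda(\alpha\alpha')\geq Q$ by admissibility, and $T$ is large. So $w=0$ and $h=0$. Then $f_if_j$ is a square, and since both forms are primitive and irreducible, $f_i=f_j$.
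\end{proof}

\subsection{Proof of Theorem \ref{thm:h2}}

Take an admissible triple of level $Q$. Lemma \ref{lem:block} attaches a number $b$ to $v$, and a number $b'$ to each $v'$ of Lemma \ref{lem:second}. There are $O(\log H)$ possible values of $b'$, and we assign to the triple the most frequent one. The triple then produces
\[
\gg\frac{Q'^{3/2}}{H^{1+\ep}}\cdot\frac{Q^{1/2}}b\cdot\frac{Q'^{1/2}}{b'}
\]
pairs $(P,P')$ over which $f$ lies. Here we use that $f$ and $\det P'$ determine $\alpha'$ and $\pm v'$. Similarly, $f$ and $\det P$ determine $\alpha$, so distinct admissible triples produce distinct $(f,P,P')$.

By Proposition \ref{prop:gap} and Lemma \ref{lem:block}(b), the number of admissible triples with given $(Q,b,b')$ is therefore
\[
\ll\frac{H^{1+\ep}}{Q'^{3/2}}\,Q^3\Bigl(1+\frac{t^2}Q\Bigr)Q'^3\Bigl(1+\frac{t^2}{Q'}\Bigr)
\ll t^2H^{1+\ep}Q^3Q'^{3/2}=t^2T^{3/2}H^{4+\ep}.
\]
There are $O(\log^3H)$ choices of $(Q,b,b')$. Each subgroup of $S_f$ of order four is generated by the classes of some admissible triple. So $(\#S_f)^2$ is bounded by a constant times one plus the number of admissible triples containing $f$, and
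\[
\sum_{f\in\cF(H,t)}(\#S_f)^2\ll t^2H^{4+2\eta}.
\]
Divide by $t^2$, sum over powers of two $t$ and $H$, and apply Lemma \ref{lem:reduction}. Since $\eta$ is arbitrary, Theorem \ref{thm:h2} follows. $\Box$

\section{The $3$-torsion over multiples of a given integer}

In this section we prove Theorem \ref{thm:h3}. Write $X=an$, where we may assume $n\geq1$, and denote the sum in the theorem by $S(a,n)$.

\subsection{The range where $n$ is large}

\begin{proposition}\label{prop:large}
We have $S(a,n)\ll X^\ep(a+a^{5/6}n^{1/2}+a^{1/3}n)$.
\end{proposition}

\begin{proof}
There are $(h_3(d)-1)/2$ cubic fields of discriminant $d$. By Lemma \ref{lem:reduction}, it is enough to fix $t$ and count the primitive irreducible cubic forms $f$ with $a\mid\Delta(f)$ and $|f|\leq B$, where $B\asymp X^{1/4}$.

For $r\in\P^1(\Z/a\Z)$, let $\Lambda_r$ be the lattice of integral cubic forms vanishing to order at least two at $r$ modulo each $p\mid a$. It has index $a^2$. Each of our forms lies in one of these $O(a^{1+\ep})$ lattices. We use two ${\rm SL}_2$-invariants of a pair of cubic forms: the resultant, and the nondegenerate alternating pairing given in terms of coefficients by
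\[
[f,g]=3f_0g_3-f_1g_2+f_2g_1-3f_3g_0.
\]
Invariance gives $\Res(f,g)\ll|f|^3|g|^3$ and $[f,g]\ll|f||g|$. For $f,g\in\Lambda_r$ we have
\begin{equation}\label{eq:div}
a^2\mid\Res(f,g),\qquad a\mid[f,g].
\end{equation}
Indeed, after moving $r$ to $(1:0)$, the coefficients $f_0,f_1,g_0,g_1$ are divisible by $a$, and so are two columns of the Sylvester matrix.

Let $\Lambda$ be the lattice generated by those of our forms that lie in $\Lambda_r$. Let $k$ be its rank, and $g_1,\ldots,g_k$ a reduced basis, in order of increasing size. Since $\Lambda$ is generated by vectors of size at most $B$, it has $O(B^k/\prod|g_i|)$ such vectors. We consider each nonzero rank.
\begin{itemize}
\item If $k=1$, then $\Lambda$ contains only two primitive forms.
\item If $k=2$, then $\Res(g_1,g_2)\neq0$, since otherwise every form in $\Lambda$ would share a root with one irreducible form, and be proportional to it. So \eqref{eq:div} gives $|g_1||g_2|\gg a^{2/3}$.
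\item If $k=3$, one of our irreducible forms is not proportional to $g_1$, and their resultant gives $B|g_1|\gg a^{2/3}$. The alternating pairing cannot vanish on a space of dimension three, so $|g_2||g_3|\gg a$.
\item If $k=4$, then $\prod|g_i|\gg a^2$, because $\Lambda\subset\Lambda_r$.
\end{itemize}
Hence $\Lambda_r$ contains $O(1+B^2a^{-2/3}+B^4a^{-5/3})$ of our forms. Summing over $r$ proves the proposition.
\end{proof}

\subsection{The range where $n$ is small}

We use the following result of Heath-Brown--Pierce \cite[Proposition 2.1]{HBP}. Suppose $\frac14Y^{1/6}\leq Z\leq Y$. Then, for all but $O(Y^\ep)$ squarefree $d\in[Y,2Y)$,
\begin{equation}\label{eq:HBP}
h_3(-d)\ll Y^{1/2+\ep}\bigl(Z^{-1}+Z^{-2}R(d)\bigr).
\end{equation}
Here $R(d)$ is the number of pairs of distinct primes $p,p'\in[Z,2Z)$ for which $4(pp')^3=u^2+dv^2$ has a solution in nonzero integers with $(v,pp')=1$.

\begin{proposition}\label{prop:small}
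If $a^{1/5}\leq n\leq a$, then $S(a,n)\ll X^\ep a^{3/8}n^{9/8}$.
\end{proposition}

\begin{proof}
By Scholz's reflection theorem \cite{Scholz}, $h_3(d)\leq3h_3(-3d)$. It is thus enough to sum $h_3(-d)$ over the squarefree multiples $d$ of $a$ in $[Y,2Y)$, where $a\leq Y\leq3X$. Take $Z=a^{1/8}n^{3/8}$, so that $X^{1/6}\leq Z\leq a$.

Put $w=pp'$. The sum of $R(d)$ is at most twice the number of triples of positive integers with
\[
w\ll Z^2,\quad u\ll Z^3,\quad v\ll Z^3Y^{-1/2},\quad (v,w)=1,\quad u^2\equiv4w^3\pmod{av^2}.
\]
As $a$ is squarefree and $(v,w)=1$, the congruence has $O(X^\ep)$ solutions $u$ modulo $av^2$. Therefore
\[
\sum_dR(d)\ll X^\ep Z^2\sum_v\Bigl(1+\frac{Z^3}{av^2}\Bigr)\ll X^\ep Z^5Y^{-1/2},
\]
where we have used $Y\ll a^2$. The exceptional $d$ contribute $O(X^{1/2+\ep})$ by the trivial bound on class numbers, and $X^{1/2}\leq Z^3$. So \eqref{eq:HBP} gives $S(a,n)\ll X^\ep(nX^{1/2}/Z+Z^3)$. Both terms equal $a^{3/8}n^{9/8}$.
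\end{proof}

\subsection{Proof of Theorem \ref{thm:h3}}

We must show that $S(a,n)\ll X^\ep a^{7/15}n$. For $n\leq a^{1/5}$, the bound $h_3(d)\ll|d|^{1/3+\ep}$ of Ellenberg--Venkatesh \cite{EV} gives $S(a,n)\ll X^\ep a^{2/5}n$. For $a^{1/5}\leq n\leq a^{11/15}$, we use Proposition \ref{prop:small} and $\frac38+\frac{11}{120}=\frac7{15}$. For $n\geq a^{11/15}$, we use Proposition \ref{prop:large} and $\frac56-\frac{11}{30}=\frac7{15}$. $\Box$

\part{The Sieve}

\section{Uniformity estimates}

\subsection{A mean square estimate for quartic fields}

Let $\ba=(a_2,a_{22},a_3,a_4)$ consist of pairwise coprime squarefree integers prime to $6$, and put $D(\ba)=a_2a_{22}^2a_3^2a_4^3$. Let $N(\ba;n)$ be the number of $S_4$-quartic fields with $|\Delta(K)|\leq nD(\ba)$ having type $\sigma$ at every prime dividing $a_\sigma$. Define
\[
s_2=s_4=22/15,\qquad s_{22}=1,\qquad s_3=2.
\]
Theorem \ref{thm:meansquare} is the case $A_{22}=A_3=A_4=1$ of the following result.

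\begin{proposition}\label{prop:meansquare}
For $n\geq1$ and $A_\sigma\geq1$, we have
\[
\sum_{\ba:\ a_\sigma\leq A_\sigma}N(\ba;n)^2\ll n^{2+\ep}\prod_\sigma A_\sigma^{s_\sigma+\ep}.
\]
\end{proposition}

\begin{proof}
Put $U=n\prod A_\sigma$, $A=A_2A_4$ and $C=A_3$. For squarefree $a\leq A$ prime to $6$, for $c\leq C$, and for $1\leq\nu\leq n$, let ${\mathcal G}(a,c;\nu)$ be the set of noncyclic cubic fields with
\[
a\mid d(F),\qquad c\mid c(F),\qquad|\Delta(F)|\leq\nu ac^2.
\]
Write $c(F)=cj$. By Lemma \ref{lem:cft} and Theorem \ref{thm:h3},
\[
\#{\mathcal G}(a,c;\nu)\ll U^\ep\sum_{j\leq\sqrt\nu}S(a,\nu/j^2)\ll U^\ep\nu A^{7/15}.
\]
Let $h(a,c;\nu)$ be the sum of $h_2(F)$ over this set. A given field belongs to ${\mathcal G}(a,c;\nu)$ for $O(U^\ep)$ pairs $(a,c)$. So Cauchy--Schwarz and Theorem \ref{thm:h2} yield
\begin{equation}\label{eq:CS}
\sum_{a,c}h(a,c;\nu)^2\ll U^\ep\nu A^{7/15}\sum_{|\Delta(F)|\leq\nu AC^2}h_2(F)^2\ll U^\ep\nu^2A^{22/15}C^2.
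\end{equation}

Now let $K$ be counted by $N(\ba;n)$, with cubic resolvent $F$. By \S3.2, we have $\Delta(K)=\Delta(F)(a_{22}a_4j)^2$ for some $j\leq\sqrt n$, and $F\in{\mathcal G}(a_2a_4,a_3;n/j^2)$. Lemma \ref{lem:cft} gives
\[
N(\ba;n)\ll U^\ep\sum_{j\leq\sqrt n}h(a_2a_4,a_3;n/j^2).
\]
Each pair $(a,c)$ arises from $O(U^\ep A_{22})$ tuples $\ba$. The proposition follows from \eqref{eq:CS} and the triangle inequality in $\ell^2$.
\end{proof}

\subsection{Pairs with much common ramification}

Let $e(K_1,K_2)$ be the product of the primes $p\geq5$ ramified in both $K_1$ and $K_2$.

\begin{proposition}\label{prop:tail}
For $Y,Z\geq1$, the number of pairs of $S_4$-quartic fields with $\Ht(K_1,K_2)\leq Y$ and $e(K_1,K_2)>Z$ is $O(Y^{1+\ep}Z^{-1/30})$.
\end{proposition}

\begin{proof}
For nontrivial types $\sigma$ and $\tau$, let $e_{\sigma,\tau}$ be the product of the primes $p\geq5$ at which $K_1$ has type $\sigma$ and $K_2$ has type $\tau$. Put $a_\sigma=\prod_\tau e_{\sigma,\tau}$ and $a'_\tau=\prod_\sigma e_{\sigma,\tau}$, and write
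\[
|\Delta(K_1)|=n_1D(\ba),\qquad|\Delta(K_2)|=n_2D(\ba').
\]
The primes $2$ and $3$ contribute bounded factors to all the discriminants. So by \eqref{eq:table},
\[
\Ht(K_1,K_2)\asymp n_1n_2\prod e_{\sigma,\tau}^{w(\sigma,\tau)}.
\]
Restrict to dyadic ranges $n_i\asymp N_i$ and $e_{\sigma,\tau}\asymp E_{\sigma,\tau}$; there are $O(Y^\ep)$ of these. The number of pairs in one range is at most the sum of $N(\ba;2N_1)N(\ba';2N_2)$ over the arrays $(e_{\sigma,\tau})$. Each $\ba$, and each $\ba'$, comes from $O(Y^\ep)$ arrays. By Cauchy--Schwarz and Proposition \ref{prop:meansquare}, this sum is
\[
\ll Y^\ep N_1N_2\prod E_{\sigma,\tau}^{(s_\sigma+s_\tau)/2}
\ll Y^{1+\ep}\prod E_{\sigma,\tau}^{(s_\sigma+s_\tau)/2-w(\sigma,\tau)}.
\]
The last exponent equals $-1/30$ for $(\sigma,\tau)=(2,2)$, and $-1/2$ for $(3,3)$. In all other cases it is at most $26/15-2$. Since $\prod E_{\sigma,\tau}\gg Z$, the proposition follows.
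\end{proof}

\section{Carrying out the sieve}

Let $N(Y)$ be the number of ordered pairs of $S_4$-quartic fields of height at most $Y$, with no condition on their quadratic resolvents.

\subsection{Inclusion-exclusion}

For quartic \'etale algebras $A_1,A_2$ over $\Q_p$, put
\[
\rho(A_1,A_2):=\Delta(A_1)\Delta(A_2)\,\Delta(A_1\otimes A_2)^{-1/4}.
\]
The tensor product of the two maximal orders has discriminant $\Delta(A_1)^4\Delta(A_2)^4$. So $\rho\geq1$, with equality if either algebra is unramified. For $p\geq5$, the table \eqref{eq:table} gives $\rho\leq p^3$.

A {\it pattern} $\pi$ consists of a squarefree integer $e=e(\pi)$ prime to $6$, and a pair of quartic \'etale algebras over $\Q_p$ for each $p\mid6e$, both ramified when $p\mid e$. There are $O(e^\ep)$ patterns with a given $e$. Let $\rho(\pi)\ll e^3$ be the product of the local factors $\rho$.

For squarefree $k$ prime to $6e$, let $N_{\pi,k}(Y)$ count the pairs $(K_1,K_2)$ which have the completions prescribed by $\pi$, are both ramified at every $p\mid k$, and satisfy $|\Delta(K_1)\Delta(K_2)|\leq\rho(\pi)Y$. Summing against $\mu(k)$ isolates the pairs with $e(K_1,K_2)=e$, and for these the last inequality says exactly that $\Ht(K_1,K_2)\leq Y$. Thus
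\[
N(Y)=\sum_{\pi,k}\mu(k)N_{\pi,k}(Y).
\]
Every pair counted by $N_{\pi,k}(Y)$ has height at most $Y$, because the omitted factors $\rho$ are at least $1$. It also has $ek\mid e(K_1,K_2)$, so it is counted for $O(Y^\ep)$ choices of $(\pi,k)$. Proposition \ref{prop:tail} therefore gives
\begin{equation}\label{eq:sieve}
N(Y)=\sum_{e(\pi)k\leq Z}\mu(k)N_{\pi,k}(Y)+O(Y^{1+\ep}Z^{-1/30}).
\end{equation}

\subsection{The two-term expansion}

The conditions defining $N_{\pi,k}$ restrict $K_1$ and $K_2$ separately to two families of the kind in Proposition \ref{prop:local}, with $M=6ek$. Let $c_1$ and $c_2$ be their densities. By partial summation, the sum of $1/|\Delta(K)|$ over the fields in the $i$th family with $|\Delta(K)|\leq z$ is $c_i\log z$ plus a constant, up to an error $O(M^{24}z^{-1/400})$. The hyperbola method now shows that the number of pairs with $|\Delta(K_1)\Delta(K_2)|\leq y$ is
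\[
c_1c_2\,y\log y+\beta_{\pi,k}\,y+O(M^{48}y^{1-1/800}),
\]
for some constant $\beta_{\pi,k}$. Take $y=\rho(\pi)Y$ and substitute in \eqref{eq:sieve}. For all $Y,Z\geq1$, we obtain
\begin{equation}\label{eq:expansion}
N(Y)=B_1(Z)\,Y\log Y+B_0(Z)\,Y+O\bigl(Z^{53}Y^{1-1/800}+Y^{1+\ep}Z^{-1/30}\bigr),
\end{equation}
where $B_0(Z)$ does not depend on $Y$, and
\[
B_1(Z)=\sum_{e(\pi)k\leq Z}\mu(k)\rho(\pi)c_1c_2.
\]

\subsection{Convergence of the coefficients}

The argument for the next lemma is that of \cite[\S12.3]{ST}. Put $\Gamma=54\cdot800$.

\begin{lemma}\label{lem:limit}
There are constants $B_0$ and $B_1$ such that $B_i(Z)=B_i+O(Z^{-1/30+\ep})$ for $i=0,1$. Moreover,
\[
B_1=\Bigl(\frac5{24}\Bigr)^2\prod_p\Bigl(1-\frac1p\Bigr)^2m_p.
\]
\end{lemma}

\begin{proof}
Let $Z\leq Z'\leq2Z$. The left side of \eqref{eq:expansion} does not depend on $Z$. So, both for $Y=Z^\Gamma$ and for $Y=2Z^\Gamma$, we have
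\[
(B_1(Z')-B_1(Z))\log Y+B_0(Z')-B_0(Z)\ll Z^{-1/30+\ep}.
\]
Subtracting the two estimates bounds $B_1(Z')-B_1(Z)$ by $O(Z^{-1/30+\ep})$. The same bound for $B_0(Z')-B_0(Z)$ follows, and summing over dyadic ranges proves the first claim.

By the formula for $c_\Sigma$, the series defining $B_1$ is $(5/24)^2$ times an Euler product. It converges absolutely, since the terms in which $p\mid ek$ have relative size $O(p^{-3/2})$. At $p\geq5$, the terms with $p\nmid ek$ give every pair $(A_1,A_2)$ the weight
\[
\frac{(1-1/p)^2}{\Delta(A_1)\Delta(A_2)\,\#\Aut(A_1)\,\#\Aut(A_2)}.
\]
The terms with $p\mid k$ remove the pairs in which both algebras are ramified, and those with $p\mid e$ restore them with the extra factor $\rho(A_1,A_2)$. At $p=2$ and $3$, every pair carries this factor. In each case the Euler factor is $(1-1/p)^2m_p$, by \eqref{eq:mass}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

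Take $Z=Y^{1/\Gamma}$. By \eqref{eq:expansion} and Lemma \ref{lem:limit},
\begin{equation}\label{eq:final}
N(Y)=B_1Y\log Y+B_0Y+O(Y^{1-1/(30\Gamma)+\ep}).
\end{equation}
It remains to remove the pairs having the same quadratic resolvent. Those with $e(K_1,K_2)>Z$ are absorbed in the error term by Proposition \ref{prop:tail}. For the others, the discriminant $d$ of the common resolvent divides $24\,e(K_1,K_2)$. Hence $|d|\leq24Z$, and also $|\Delta(K_1)\Delta(K_2)|\ll Z^3Y$.

By Lemma \ref{lem:cft} and the trivial bound on $h_3(d)$, there are $O(Zy^{1/2+\ep})$ noncyclic cubic fields with $|d(F)|\leq24Z$ and $|\Delta(F)|\leq y$. By Cauchy--Schwarz and Theorem \ref{thm:h2}, the sum of $h_2(F)$ over them is $O(Z^{1/2}y^{3/4+\ep})$. Lemma \ref{lem:cft} then gives the same bound for the number of $S_4$-quartic fields with $|d|\leq24Z$ and $|\Delta(K)|\leq y$. So the remaining pairs number $O(Z(Z^3Y)^{3/4+\ep})$, which is also absorbed in the error term.

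Thus \eqref{eq:final} holds for the pairs with distinct quadratic resolvents. By \S3.1, we obtain $N(S_4\times S_4,X)$ on setting $Y=X^{1/4}$ and dividing by $2$. This proves Theorem \ref{thm:main}, with $C_1=B_1/8$, $C_0=B_0/2$, and any $\delta<1/(120\Gamma)$. $\Box$

\end{document}
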